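\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{The Manton--Ruback Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\Sk}{\mathcal S}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Minimality of the identity in the Skyrme model]{Global minimality and sharp stability of the identity\\ in the Skyrme model on the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

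\begin{abstract}
We prove the conjecture of Manton and Ruback that, on a round three-sphere of radius $L\leq\sqrt2$, the homothety onto the unit sphere minimizes the Skyrme energy among maps of degree one. This range of radii is optimal, and the best earlier result, due to Rivi\`ere, covered $L\leq\sqrt{3/2}$. The result holds for all maps of finite energy and comes with a sharp stability estimate, which is quartic at the critical radius. For $L$ slightly larger than $\sqrt 2$ we show that the minimizer is a smooth hedgehog, unique up to isometries. For stability we adapt the M\"obius centering argument used by Guerra, Lamy and Zemas for almost conformal maps. Minimality rests on an eigenvalue bound for a Schr\"odinger operator. Llarull's Dirac operator method gives a version of this bound which involves only the distortion of areas.
\end{abstract}

\maketitle

\section{Introduction}

Many energies in geometry and field theory are bounded from below by a topological invariant. When such a bound is attained, the minimizers solve first order equations and can often be classified. When it is not, it may be hard to identify a minimizer even if there is an obvious candidate. A well-known example is Skyrme's model of nucleons \cite{Skyrme,MS}, which we consider here on a round three-sphere.

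For $u\in W^{1,2}(\S^3;\S^3)$, let $\lambda_1,\lambda_2,\lambda_3$ be the singular values of $\nabla u$ and let $J_u$ be its Jacobian. We set
\[
e_2(u):=\frac13\sum_i\lambda_i^2\,,\qquad e_4(u):=\frac13\sum_{i<j}\lambda_i^2\lambda_j^2\,,\qquad E_k(u):=\fint_{\S^3}e_k(u)\,,
\]
so that $3e_2=|\nabla u|^2$ and $3e_4=|{\wedge^2}\nabla u|^2$. If the domain is dilated to have radius $L$, the \textit{Skyrme energy} $\int|\nabla u|^2+|{\wedge^2}\nabla u|^2$ becomes $6\pi^2L^{-1}\Sk_\mu(u)$, where
\[
\Sk_\mu(u):=\mu E_2(u)+E_4(u)\,,\qquad \mu:=L^2\,.
\]
For maps of finite energy, $\deg u:=\fint_{\S^3}J_u$ is an integer \cite{EM}. Our admissible class and our deficit are
\begin{gather*}
\A:=\{u\in W^{1,2}(\S^3;\S^3):\ E_4(u)<\infty\,,\ \deg u=1\}\,,\\
\delta_\mu(u):=\Sk_\mu(u)-\Sk_\mu(\id)=\Sk_\mu(u)-\mu-1\,.
\end{gather*}
The identity is always a critical point, but it attains the topological bound $\Sk_\mu\geq2\sqrt\mu$ only for $\mu=1$. Manton and Ruback \cite{MR} found that it is unstable for $\mu>2$, and their work led to the following problem.

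\begin{conjecture}
For $0<L\leq\sqrt2$, the identity minimizes the Skyrme energy among maps of degree one.
\end{conjecture}

We prove this conjecture in a quantitative form. For $\xi\in\R^4$, let $\phi_\xi$ be the M\"obius map given by the time-one flow of the vector field $\xi^\top(x):=\xi-\langle\xi,x\rangle x$. We use the distance
\[
D(u,v)^2:=\fint_{\S^3}|u-v|^2+|\nabla u-\nabla v|^2+|{\wedge^2}\nabla u-{\wedge^2}\nabla v|^2\,.
\]

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all $\mu\in(0,2]$ and $u\in\A$,
\begin{equation}\label{eq:main}
\delta_\mu(u)\geq c\,\mu\inf_{R\in\SO(4),\ \xi\in\R^4}\Big(D(u,R\phi_\xi)^2+(2-\mu)|\xi|^2+|\xi|^4\Big)\,.
\end{equation}
In particular, for $0<L\leq\sqrt2$ the minimizers of the Skyrme energy in $\A$ are exactly the rotations.
\end{theorem}

\begin{remark}[Sharpness]\label{rem:sharp}
Neither the range of $\mu$ nor the exponents in \eqref{eq:main} can be improved, see Appendix \ref{app:opt}.
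\end{remark}

Since \eqref{eq:main} includes the endpoint $\mu=2$, it also determines the minimizers just after the loss of stability. We call $H\colon\S^3\to\S^3$ a \textit{hedgehog} if it commutes with all orthogonal maps which fix a given $e\in\S^3$. This means that $H(\cos\vartheta\,e+\sin\vartheta\,n)=\cos h(\vartheta)\,e+\sin h(\vartheta)\,n$ for some profile $h$ and all unit vectors $n\perp e$.

\begin{theorem}\label{thm:hedgehog}
There is $\varepsilon_0>0$ with the following property. For each $\mu\in(2,2+\varepsilon_0)$ there is a smooth hedgehog diffeomorphism $H_\mu$, with $\|H_\mu-\id\|_{C^2}\sim(\mu-2)^{1/2}$, such that the minimizers of $\Sk_\mu$ in $\A$ are exactly the maps $R_1\circ H_\mu\circ R_2$, where $R_1,R_2\in\SO(4)$.
\end{theorem}

Minimality of the identity for $L\leq1$ and its linear stability for $L<\sqrt2$ go back to Manton and Loss \cite{Manton,Loss}. Using a quadratic relaxation on differential forms, Rivi\`ere \cite{Riviere} proved minimality and uniqueness for $L\leq\sqrt{3/2}$. The remaining range is recorded as open in \cite{GLZhopf}. The branch of hedgehogs which bifurcates at $L=\sqrt2$ has been studied numerically and by formal expansions \cite{MR,Bratek}. The point of Theorem \ref{thm:hedgehog} is that it is minimizing among all maps. We do not know whether this persists for all $L>\sqrt2$, or on $\R^3$.

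For the related Faddeev--Skyrme energy $\int|\nabla h|^2+\varrho^{-2}|h^*\omega_{\S^2}|^2$ of maps $h\colon\S^3\to\S^2$, minimality of the Hopf map was proved by Guerra, Lamy and Zemas \cite{GLZhopf} for $\varrho\leq1$ and by Wang and Zhang \cite{WZ} for $\varrho\leq\sqrt2$. Averaging this energy over the Hopf projections of $u\in\A$ gives a multiple of $\Sk_\mu(u)$ with $\mu=\varrho^2/2$. For our problem, these results thus give the range $L\leq1$.

\subsection*{Sketch of proof}
Our proof rests on an eigenvalue bound, which has an analogue in the argument of Guerra, Lamy and Zemas \cite{GLZ} for the stability of the M\"obius group, which builds on \cite{HZ,LZ} and on a centering device in the spirit of Hersch \cite{Hersch}. Given a smooth map $u$ of degree one, there is a M\"obius map $\phi$ such that $v=u\circ\phi^{-1}$ has zero mean. Since $|v|=1$, Poincar\'e's inequality gives $E_2(v)\geq1$, and the spectral gap makes this inequality stable.

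Now let $\psi^2$ be the conformal factor of $\phi$. Then $\fint\frac43|\nabla\psi|^2+\psi^2=1$, so the inequality $E_2(v)\geq1$ can be written as
\begin{equation}\label{eq:centering}
\fint_{\S^3}\frac43|\nabla\psi|^2+\psi^2\leq\fint_{\S^3}e_2(u)\,\psi^2\,.
\end{equation}
In other words, the operator $-\frac43\Delta+1-e_2(u)$ is not positive. We add $\fint\psi^2$ to both sides and use the sharp inequality $\|\psi\|_4^2\leq\fint\frac23|\nabla\psi|^2+\psi^2$ of \cite{BV,Beckner}. The result is $\fint(1+e_2(u))^2\geq4$, which is the conjecture at $\mu=2$, except that $e_2^2$ appears in place of the smaller quantity $e_4$.

The Skyrme term only controls areas, so we introduce the \textit{area density}
\[
f_u:=\tfrac13(\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3)\,,
\]
which satisfies both $f_u\leq e_2(u)$ and $f_u^2\leq e_4(u)$. Proposition \ref{prop:eigen} shows that \eqref{eq:centering} holds with $f_u$ in place of $e_2(u)$, provided that $\psi$ may be an arbitrary function. The function $\psi$ then tells us how to center $u$, and the spectral gap argument of \cite{GLZ} yields \eqref{eq:main}. For Theorem \ref{thm:hedgehog} we center with a family of hedgehogs instead of M\"obius maps.

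\begin{remark}[Relation to Llarull's theorem]
For smooth maps, Proposition \ref{prop:eigen} is a conformal reformulation of the estimate behind Llarull's scalar curvature theorem \cite{Llarull}, and we claim no novelty for it in that case. The path of connections which we use appears in \cite{LSW}. A spectral version of Llarull's theorem is proved in \cite{Chow}, and a version for Lipschitz maps in \cite{CHS}. Bochner formulas are also combined with sharp scalar inequalities in \cite{FL,WZ}. Maps in $\A$ need not be continuous, and we do not know whether they can be approximated in energy by smooth maps. We therefore smooth the connection rather than the map.
\end{remark}

\subsection*{Plan of the paper}
Section \ref{sec:prelim} contains preliminary facts. The eigenvalue bound is proved in Section \ref{sec:eigen}, and the two theorems in Sections \ref{sec:main} and \ref{sec:hedgehog}. Appendix \ref{app:opt} justifies Remark \ref{rem:sharp}.

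\subsection*{Notation}
We identify $\R^4$ with the quaternions $\HH$, and $\S^3$ with $\mathrm{SU}(2)$. Averages $\fint$ without a domain, and the norms $\|\cdot\|_p$, refer to the normalized measure on $\S^3$. Gradients are tangential, and maps into $\S^3$ are regarded as $\R^4$-valued. We write $a\lesssim b$ if $a\leq Cb$ for an absolute constant $C$, and $a\sim b$ if $a\lesssim b\lesssim a$.

\section{Analysis on $\S^3$ and the Maurer--Cartan form}\label{sec:prelim}

\subsection{Spherical harmonics}
The eigenvalue of $-\Delta$ on harmonics of degree $k$ is $k(k+2)$. Hence, if $v\in W^{1,2}(\S^3;\R^4)$ has mean $m$ and first order part $Ax$, then
\begin{equation}\label{eq:gap}
\fint|\nabla v|^2-3\fint|v-m|^2\geq\frac58\fint|\nabla(v-Ax)|^2\,.
\end{equation}
We also need Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Lieb}, in the dual form given by Beckner \cite{Beckner}. If $\psi=\sum_k\psi_k$ is the expansion of a function on $\S^3$ in spherical harmonics, then
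\begin{equation}\label{eq:beckner}
\|\psi\|_4^2\leq\sum_{k\geq0}\gamma_k\|\psi_k\|_2^2\,,\qquad
\gamma_k:=\frac{\Gamma(\frac34)\Gamma(k+\frac94)}{\Gamma(\frac94)\Gamma(k+\frac34)}\,.
\end{equation}
The next lemma is a case of the degenerate stability discovered by Frank \cite{Frank}, see also \cite{BDS}. We include its short proof.

\begin{lemma}\label{lem:sobolev}
Let $N(\psi):=\fint\frac23|\nabla\psi|^2+\psi^2$. If $\psi\geq0$ and $\|\psi\|_4=1$, then $s:=N(\psi)-1\geq0$. If moreover $s\leq1$, then the first order part $\ell$ of $\psi$ satisfies
\[
\|\ell\|_2^4+\|\psi^2-1-2\ell\|_2^2\lesssim s\,.
\]
\end{lemma}

\begin{proof}
The eigenvalues of $N$ are $n_k=1+\frac23k(k+2)$. We have $\gamma_0=n_0$, $\gamma_1=n_1$, $\gamma_2=\frac{39}7\leq\frac9{10}n_2$, and
\[
\frac{\gamma_{k+1}}{\gamma_k}=1+\frac6{4k+3}\leq1+\frac{4k+6}{2k^2+4k+3}=\frac{n_{k+1}}{n_k}\,.
\]
Write $\psi=a+\ell+r$ with $a=\fint\psi\geq0$. Then \eqref{eq:beckner} gives $1\leq N(\psi)-\frac1{10}N(r)$. Hence $\|r\|_4^2\leq N(r)\leq10s$ and $a^2+3\|\ell\|_2^2=1+O(s)$.

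Let $s\leq1$. Since $\fint\ell^4=2\|\ell\|_2^4$ and $r$ is orthogonal to affine functions,
\begin{align*}
1=\fint\psi^4&\leq(a^2+3\|\ell\|_2^2)^2-7\|\ell\|_2^4+4\fint(3a\ell^2+\ell^3)r+C\|r\|_4^2\\
&\leq1-7\|\ell\|_2^4+C\|\ell\|_2^2\sqrt s+Cs\,.
\end{align*}
Thus $\|\ell\|_2^4\lesssim s$. It follows that $|a-1|\lesssim\sqrt s$ and $\|\psi-1-\ell\|_4\lesssim\sqrt s$. We conclude by writing $\psi^2-1-2\ell=\ell^2+(\psi-1-\ell)(\psi+1+\ell)$.
\end{proof}

\subsection{Conformal maps and the area density}
We have $\phi_\xi^{-1}=\phi_{-\xi}$. For $\xi=te$ with $|e|=1$, the conformal factor of $\phi_\xi$ is
\begin{equation}\label{eq:rho}
\rho_\xi(x)=\frac1{\cosh t+\sinh t\,\langle e,x\rangle}=1-\langle\xi,x\rangle+O(|\xi|^2)\quad\text{as }\xi\to0\,.
\end{equation}
Precomposition with $\phi_\xi$ preserves $\A$ and multiplies the singular values by $\rho_\xi$. In particular it preserves $\fint f_u^{3/2}$. The elementary inequalities
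\begin{equation}\label{eq:pointwise}
|J_u|^{2/3}\leq f_u\leq e_2(u)\,,\qquad f_u^2\leq e_4(u)
\end{equation}
give $\fint f_u^{3/2}\geq1$ for $u\in\A$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
E_4(u)\geq1\,,\qquad E_2(u)\geq\fint f_u\geq\frac1{E_4(u)}\qquad\text{for all }u\in\A\,.
\end{equation}

\subsection{Null-Lagrangians}
For $u\in\A$, consider the $\operatorname{Im}\HH$-valued form $\theta:=\bar u\,du\in L^2$. Let $\{\tau_i\}$ be an orthonormal frame which diagonalizes $\nabla u^t\nabla u$. The quaternions $\theta(\tau_i)$ are orthogonal and have lengths $\lambda_i$, so that
\begin{equation}\label{eq:theta}
|(\theta\wedge\theta)(\tau_i,\tau_j)|=2\lambda_i\lambda_j\quad(i\neq j)\,,\qquad\theta\wedge\theta\wedge\theta=-6J_u\,\mathrm{vol}_{\S^3}\,.
\end{equation}

\begin{lemma}\label{lem:null}
For $u\in\A$ we have $d\theta=-\theta\wedge\theta\in L^2$ and $\fint uJ_u=0$.
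\end{lemma}

\begin{proof}
Take smooth $\HH$-valued maps $u_k\to u$ in $W^{1,2}$. Passing to the limit in $d(\bar u_k\,du_k)=d\bar u_k\wedge du_k$ gives $d\theta=d\bar u\wedge du=-\theta\wedge\theta$, which lies in $L^2$ by \eqref{eq:theta}. We can therefore pass to the limit in $\int du_k\wedge d\theta=0$. Finally, $du\wedge d\theta=-u\,\theta\wedge\theta\wedge\theta=6uJ_u\,\mathrm{vol}_{\S^3}$.
\end{proof}

\subsection{Almost isometric maps}
The following lemma adapts the spectral gap argument of \cite{HZ,GLZ}.

\begin{lemma}\label{lem:iso}
Let $v\in\A$ and $\kappa:=|E_2(v)-1|+E_4(v)-1$. Then $D(v,R)^2\lesssim\kappa$ for some $R\in\SO(4)$. If $\fint v=0$, then $\kappa\leq\delta_2(v)$.
\end{lemma}

\begin{proof}
If $\fint v=0$, then $E_2(v)\geq1$ by \eqref{eq:gap}, which gives the last claim. For the first one we may assume that $\kappa$ is small, because $D(v,\id)^2\lesssim1+\kappa$.

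We integrate the inequality $|t|^{4/3}-1-\frac43(t-1)\gtrsim\min\{|t-1|^2,|t-1|\}$ with $t=J_v$. By \eqref{eq:pointwise} this gives $\|J_v-1\|_1^2\lesssim\kappa$. By Lemma \ref{lem:null}, the mean of $v$ is $m=\fint(1-J_v)v$, so $|m|^2\lesssim\kappa$. As $|v|=1$, the left-hand side of \eqref{eq:gap} equals $3(E_2(v)-1+|m|^2)$. Hence $\|v-Ax\|_{W^{1,2}}^2\lesssim\kappa$.

Since $|A|\leq2$, we have $|\langle(A^tA-I)x,x\rangle|\leq3|Ax-v(x)|$ on $\S^3$. Norms on symmetric matrices are equivalent, so $|A^tA-I|^2\lesssim\kappa$. By polar decomposition there is $R\in\mathrm O(4)$ with $\|v-R\|_{W^{1,2}}^2\lesssim\kappa$.

Considering separately the cases $|\nabla v-\nabla R|\leq1$ and $|\nabla v-\nabla R|>1$, we see that
\[
|{\wedge^2}\nabla v-{\wedge^2}\nabla R|^2\lesssim|\nabla v-\nabla R|^2+\sum_{i<j}(\lambda_i\lambda_j-1)^2\,.
\]
The last sum has average $3(E_4(v)-2\fint f_v+1)\lesssim\kappa$, by \eqref{eq:holder}. Thus $D(v,R)^2\lesssim\kappa$. Finally, $J_v$ is trilinear in $(v,\nabla v,{\wedge^2}\nabla v)$, so $|1-\det R|\leq\|J_v-J_R\|_1\lesssim\sqrt\kappa$. This forces $R\in\SO(4)$.
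\end{proof}

\section{An eigenvalue bound for the area density}\label{sec:eigen}

In this section we prove the following improvement of \eqref{eq:centering}.

\begin{proposition}\label{prop:eigen}
For every $u\in\A$ there is $\psi\in W^{1,2}(\S^3)$, with $\psi\geq0$ and $\|\psi\|_4=1$, such that
\[
\fint\frac43|\nabla\psi|^2+\psi^2\leq\fint f_u\,\psi^2\,.
\]
\end{proposition}

\subsection{Smoothing of connections}
If a connection form is only in $L^2$, ordinary mollification approximates its curvature only in $L^1$. We instead build a smooth bundle out of parallel transports, in the spirit of lattice gauge theory \cite{Luscher}. See \cite{PR} for other approximation results for weak connections.

\begin{lemma}\label{lem:smooth}
Let $Y:=\S^3\times\R$ and let $A\in L^2_{\rm loc}$ be an $\operatorname{Im}\HH$-valued $1$-form on $Y$. Assume that $F:=dA+A\wedge A$ is in $L^2(Y)$ and vanishes outside $\S^3\times[0,T]$. For small $\varepsilon>0$ there is a smooth $\mathrm{SU}(2)$-bundle over $Y$ with a smooth connection, whose curvature $F_\varepsilon$ vanishes outside $\S^3\times[-1,T+1]$, such that
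\[
d_\varepsilon(y):=\min_{g\in\S^3}|\bar gF_\varepsilon(y)g-F(y)|
\]
tends to $0$ in $L^2(Y)$ as $\varepsilon\to0$. Here $F_\varepsilon(y)$ is expressed in any gauge.
\end{lemma}

\begin{proof}
\step{1. Holonomy of small triangles}
For nearby points $p,q$, let $\gamma_{p,q}\colon[0,1]\to Y$ be the short geodesic from $p$ to $q$. Given $o,p,q$ in a small ball $B$, we parametrize a triangle by $\Sigma(r,t):=\gamma_{o,\gamma_{p,q}(t)}(r)$. For every $(r,t)\in[0,1]^2$ and every function $g\geq0$,
\begin{equation}\label{eq:average}
\fint_{B\times B\times B}g(\Sigma(r,t))\,do\,dp\,dq\lesssim\fint_Bg\,.
\end{equation}
Indeed, in rescaled normal coordinates $\Sigma$ is $C^1$-close to $(1-r)o+r(1-t)p+rtq$. One of the three weights is at least $\frac13$, and we change variables in the corresponding vertex.

In particular $A$ is integrable along $\gamma_{p,q}$ for a.e.\ $(p,q)$. We set $U(p,q):=k(1)\in\S^3$, where $k'=kA(\gamma_{p,q}')$ and $k(0)=1$. Then $U(q,p)=\overline{U(p,q)}$. Define
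\begin{gather*}
\omega(o,p,q):=U(o,p)U(p,q)U(q,o)-1\,,\\
F^o:=U(o,\cdot)\,F\,U(\cdot,o)\,,\qquad I:=\int_{[0,1]^2}|F(\partial_r\Sigma,\partial_t\Sigma)|\,.
\end{gather*}
We claim that, for a.e.\ $(o,p,q)$,
\begin{equation}\label{eq:stokes}
|\omega|\leq I\,,\qquad\Big|\omega-\int_{[0,1]^2}F^o(\partial_r\Sigma,\partial_t\Sigma)\Big|\leq I^2\,.
\end{equation}
Suppose first that $A$ is smooth. The gauge transformation $U(o,\cdot)$ turns $A$ into a form $A^o$ with curvature $F^o$ and with no radial component at $o$. Hence $A^o(\gamma_{p,q}'(t))=\int_0^1F^o(\partial_r\Sigma,\partial_t\Sigma)\,dr$. Since $1+\omega$ is the transport of $A^o$ along $\gamma_{p,q}$, we get \eqref{eq:stokes}.

In general, convolution on the group $Y$ gives smooth forms $A_j\to A$ in $L^2_{\rm loc}$ whose curvatures converge to $F$ in $L^1_{\rm loc}$. By \eqref{eq:average}, along a subsequence $A_j$ converges in $L^1$ on a.e.\ segment, and $A_j$ and its curvature converge in $L^1(dr\,dt)$ on a.e.\ triangle. So \eqref{eq:stokes} passes to the limit.

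Now fix $y_0\in Y$, and let $B:=B_{2\varepsilon}(y_0)$ and $h^2:=\int_B|F|^2$. Note that $h\to0$ as $\varepsilon\to0$, uniformly in $y_0$. Since $|\partial\Sigma|\lesssim\varepsilon$, \eqref{eq:average} shows that the average of $I^2$ over all triples is $\lesssim h^2$. We can thus choose $o\in B$ with
\begin{equation}\label{eq:omega1}
\fint_{B\times B}|\omega(o,p,q)|^2\,dp\,dq\lesssim h^2\,.
\end{equation}
Suppose in addition that $y_0$ is an $L^2$-Lebesgue point of $A$ and $F$. Then $h=O(\varepsilon^2)$ and, in normal coordinates at $y_0$,
\[
|F^o-F(y_0)|\leq|F-F(y_0)|+2|F(y_0)|\,|U(o,\cdot)-1|\,.
\]
Moreover $|U(o,\Sigma(r,t))-1|\lesssim\varepsilon\int_0^1|A|(\Sigma(r',t))\,dr'$. By \eqref{eq:average}, \eqref{eq:stokes} and Chebyshev's inequality, $o$ can then be chosen so that also
\begin{equation}\label{eq:omega2}
\varepsilon^{-2}\fint_{B\times B}\big|\omega(o,p,q)-\tfrac12F(y_0)(p-o,q-o)\big|\,dp\,dq\to0\quad\text{as }\varepsilon\to0\,.
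\end{equation}

\step{2. Construction of the bundle}
Let $\zeta_y(p):=c_\varepsilon\zeta(\operatorname{dist}(y,p)/\varepsilon)$ be a smooth real bump function supported in $B_\varepsilon(y)$, normalized so that $m_y:=\zeta_y^2$ has integral $1$. We regard $L^2(Y;\HH)$ as a right $\HH$-module with the product $\int\bar ab$, and define
\[
(T_ya)(p):=\zeta_y(p)\int U(p,q)\zeta_y(q)a(q)\,dq\,.
\]
These operators are self-adjoint and $\HH$-linear, and they depend smoothly on $y$.

For $y\in B_\varepsilon(y_0)$, conjugation by the multiplication operator $U(o,\cdot)$ turns $T_y$ into $\Pi_y+\Omega_y$. Here $\Pi_y$ is the projection onto $\zeta_y\HH$, and $\Omega_y$ has kernel $\zeta_y(p)\omega(o,p,q)\zeta_y(q)$. From now on $d$ denotes the differential in $y$. By \eqref{eq:omega1},
\begin{equation}\label{eq:Omega}
\|\Omega_y\|+\varepsilon\|d\Omega_y\|\lesssim h\,,\qquad\varepsilon\|d\Pi_y\|\lesssim1\,.
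\end{equation}
For small $\varepsilon$ the spectrum of $T_y$ is therefore close to $\{0,1\}$. The spectral projection $P_y$ for the part near $1$ has rank one over $\HH$ and is smooth in $y\in Y$. Its ranges form a quaternionic line bundle, which we equip with the $\mathrm{SU}(2)$-connection $P\,d$.

\step{3. Computation of the curvature}
We keep the conjugation of Step 2. Expanding the resolvent in the contour integral for $P_y$ and using \eqref{eq:Omega}, we find that the unit section $\sigma_y:=P_y\zeta_y/\|P_y\zeta_y\|$ satisfies
\[
\sigma_y=\zeta_y+\eta_y+O(h^2)\,,\qquad\eta_y:=(1-\Pi_y)\Omega_y\zeta_y\,,
\]
where the differential of the error is $O(h^2/\varepsilon)$. Explicitly, $\eta_y=\zeta_y(b_y-\int m_yb_y)$ with $b_y(p):=\int\omega(o,p,q)m_y(q)\,dq$.

As $\int dm_y=0$, the connection form $a=\int\bar\sigma\,d\sigma$ is $O(h/\varepsilon)$. Since $\zeta_y$ is real, at $y_0$ we obtain
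\begin{align*}
F_\varepsilon=da+a\wedge a&=2\int d\zeta_y\wedge\operatorname{Im}d\eta_y+O(h^2/\varepsilon^2)\\
&=\iint\operatorname{Im}\omega(o,p,q)\,\big(dm_y(p)\wedge dm_y(q)\big)\,dp\,dq+O(h^2/\varepsilon^2)\,.
\end{align*}
We have $|dm_y|\lesssim\varepsilon^{-5}$, so \eqref{eq:omega1} yields
\begin{equation}\label{eq:domination}
|F_\varepsilon(y_0)|^2\lesssim\fint_{B_{2\varepsilon}(y_0)}|F|^2\,.
\end{equation}
This gives the claim on the support. In normal coordinates, $\int(p-o)^i\,dm_y(p)\,dp\to dy^i$ at $y_0$ as $\varepsilon\to0$. By \eqref{eq:omega2}, it follows that $d_\varepsilon\to0$ at every Lebesgue point. The right-hand side of \eqref{eq:domination} converges in $L^1(Y)$, and so $d_\varepsilon\to0$ in $L^2(Y)$ by Vitali's theorem.
\end{proof}

\subsection{Proof of Proposition \ref{prop:eigen}}
We use two standard facts about the Dirac operator of a closed spin $4$-manifold $X$, twisted by a smooth $\mathrm{SU}(2)$-connection with curvature $F$ on a bundle with fibre $\mathbb C^2$, see \cite{LM}. First, if $\hat A(X)=0$, its index is $\pm\frac1{4\pi^2}\int_X\operatorname{Re}(F\wedge F)$. Second, every spinor $\Psi$ in its kernel satisfies the Lichnerowicz identity
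\begin{equation}\label{eq:lich}
\int_X|\nabla\Psi|^2+\frac{\mathrm{scal}}4|\Psi|^2+\langle\mathcal R\Psi,\Psi\rangle=0\,,\qquad\|\mathcal R\|\leq\sum_{i<j}|F(v_i,v_j)|\,.
\end{equation}
Here $\{v_i\}$ is any orthonormal basis at the given point, and $|\cdot|$ is the quaternionic norm.

\step{1. A conformal metric}
Since $f_u\in L^2$, the operator $-\frac43\Delta+1-f_u$ has a lowest eigenvalue $\nu$. Its eigenfunction $w_0$ lies in $W^{2,2}(\S^3)\subset C^0(\S^3)$ and is strictly positive, by Harnack's inequality. If $\nu\leq0$, we take $\psi=w_0/\|w_0\|_4$. Let us assume that $\nu>0$ and derive a contradiction.

Approximating $w_0$ in $W^{2,2}$, we find smooth functions $w$ with $w_0/2\leq w\leq2w_0$ and
\[
-\tfrac43\Delta w+w=(f_u+\nu+r)\,w\,,
\]
where $\|r\|_2$ is as small as we wish. For $T>1$ we equip $X:=\S^3\times(\R/(T+4)\mathbb Z)$ with the metric $w^4g_{\S^3}+ds^2$. Its scalar curvature is
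\begin{equation}\label{eq:scal}
\mathrm{scal}=w^{-5}(-8\Delta w+6w)=6w^{-4}(f_u+\nu+r)\,.
\end{equation}

\step{2. A harmonic spinor}
Let $\chi\colon\R\to[0,1]$ be smooth, with $\chi=0$ for $s\leq0$, $\chi=1$ for $s\geq T$, and $|\chi'|\leq2/T$. By Lemma \ref{lem:null}, the curvature of $A:=\chi(s)\theta$ is
\[
F=\chi'\,ds\wedge\theta-\chi(1-\chi)\,\theta\wedge\theta\in L^2(Y)\,.
\]
By \eqref{eq:theta},
\[
\int_Y\operatorname{Re}(F\wedge F)=12\int_\R\chi'\chi(1-\chi)\,ds\int_{\S^3}J_u=4\pi^2\,.
\]
We apply Lemma \ref{lem:smooth}. The resulting connection is flat on the two simply connected ends of $Y$, so it is trivial there and closes up to a smooth connection over $X$. As $\operatorname{Re}(F_\varepsilon\wedge F_\varepsilon)$ is gauge invariant, its integral tends to $4\pi^2$. For small $\varepsilon$ the index is thus nonzero, and \eqref{eq:lich} holds for some $\Psi\neq0$.

\step{3. Conclusion}
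We use the basis $w^{-2}\tau_1,w^{-2}\tau_2,w^{-2}\tau_3,\partial_s$. From \eqref{eq:theta} and $\chi(1-\chi)\leq\frac14$ we get
\[
\|\mathcal R\|\leq\tfrac32w^{-4}f_u+C\big(T^{-1}|\nabla u|+d_\varepsilon\big)\,.
\]
In this step $C$ depends only on $w_0$ and $\nu$. By \eqref{eq:scal}, the terms containing $f_u$ cancel in \eqref{eq:lich}. Kato's inequality then shows that $z:=|\Psi|$ satisfies
\[
\int_X|\nabla z|^2+z^2\leq C\int_X\big(|r|+T^{-1}|\nabla u|+d_\varepsilon\big)z^2\,,
\]
where we have returned to the standard metric of $X$. For the first two terms on the right we use the embedding $W^{1,2}\subset L^4$ on each slice $\S^3\times\{s\}$. For the last one we use the same embedding on $X$. As $z\neq0$, this gives
\[
1\leq C\big(\|r\|_2+T^{-1}\|\nabla u\|_2\big)+C_T\|d_\varepsilon\|_{L^2(Y)}\,,
\]
with $C_T$ independent of $\varepsilon$. Choosing first $w$, then $T$, and finally $\varepsilon$, we reach a contradiction. \qed

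\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $u\in\A$, and write $f:=f_u$ and $\delta:=\delta_2(u)$.

\step{0. Reduction to the critical radius}
We have
\[
2\delta_\mu(u)=\mu\,\delta+(2-\mu)(E_4(u)-1)\,,
\]
and $E_4(u)\geq1$ by \eqref{eq:holder}. It is therefore enough to find $R\in\SO(4)$ and $\xi\in\R^4$ with
\begin{equation}\label{eq:goal}
D(u,R\phi_\xi)^2+|\xi|^4\lesssim\delta\,,\qquad|\xi|^2\lesssim\delta+E_4(u)-1\,.
\end{equation}
The last claim of the theorem follows from \eqref{eq:main}, since the infimum there vanishes only if $u$ is a rotation.

\step{1. Minimality}
Let $\psi$ be given by Proposition \ref{prop:eigen}. In the notation of Lemma \ref{lem:sobolev} we have $\fint(1+f)\psi^2\geq2N(\psi)$. Hence
\[
\|1+f-2\psi^2\|_2^2\leq\fint(1+f)^2-8N(\psi)+4\,,
\]
which we rewrite as
\begin{equation}\label{eq:key}
\fint(2f+f^2)-3\geq\|1+f-2\psi^2\|_2^2+8(N(\psi)-1)\geq0\,.
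\end{equation}
On the other hand,
\begin{equation}\label{eq:split}
\delta=2\fint(e_2(u)-f)+\fint(e_4(u)-f^2)+\Big(\fint(2f+f^2)-3\Big)\,.
\end{equation}
All three terms are nonnegative, by \eqref{eq:pointwise} and \eqref{eq:key}. Thus $\delta\geq0$, which together with Step 0 already proves the conjecture.

Since $D(u,\id)^2\lesssim1+\delta$, estimate \eqref{eq:goal} holds with $\xi=0$ if $\delta$ is bounded away from zero. From now on we assume that $\delta$ is small.

\step{2. Choice of the M\"obius map}
By \eqref{eq:key}, \eqref{eq:split} and Lemma \ref{lem:sobolev}, there is a linear function $\ell$ such that
\begin{equation}\label{eq:f}
f=1+4\ell+g\,,\qquad\|\ell\|_\infty^4+\|g\|_2^2\lesssim\delta\,.
\end{equation}
Define $\xi$ by $\langle\xi,x\rangle=-2\ell(x)$, so that $|\xi|^4\lesssim\delta$. By \eqref{eq:key},
\[
\|f-1\|_2^2=\fint f^2-2\fint f+1\leq2\Big(\fint f^2-1\Big)\leq2(E_4(u)-1)\,.
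\]
Together with \eqref{eq:f}, this proves the second estimate in \eqref{eq:goal}.

Let $v:=u\circ\phi_{-\xi}$. Then $f_v=\rho_{-\xi}^2\,f\circ\phi_{-\xi}$, and $\rho_{-\xi}^2=1-4\ell+O(|\xi|^2)$ by \eqref{eq:rho}. Hence \eqref{eq:f} and \eqref{eq:split} give
\begin{equation}\label{eq:v}
\|f_v-1\|_2^2+\fint(e_2(v)-f_v)+\fint(e_4(v)-f_v^2)\lesssim\delta\,.
\end{equation}

\step{3. The mean area density}
We claim that $\fint f_v\leq1+C\delta$. The function
\[
G(t):=\tfrac83t^{3/2}+\tfrac13-2t-t^2\,,\qquad t\geq0\,,
\]
satisfies $G(1+y)=-y^3/6+O(y^4)$ and $G'(1+y)=O(y^2)$ for $|y|\leq\frac12$. Since $|4\ell|\leq\frac12$ and $f\geq0$, we have
\[
G(f)\leq G(1+4\ell)+G'(1+4\ell)\,g+Cg^2\,.
\]
As $\fint\ell^3=0$, \eqref{eq:f} implies $\fint G(f)\leq C\delta$. By \eqref{eq:split},
\[
\frac83\Big(\fint f^{3/2}-1\Big)=\fint G(f)+\fint(2f+f^2)-3\leq C\delta\,.
\]
The claim follows from Jensen's inequality, because $\fint f_v^{3/2}=\fint f^{3/2}$.

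\step{4. Conclusion}
Step 3 and \eqref{eq:v} give $E_2(v)\leq1+C\delta$ and
\[
E_4(v)\leq\|f_v-1\|_2^2+2\fint f_v-1+C\delta\leq1+C\delta\,.
\]
By \eqref{eq:holder}, also $E_2(v)\geq1-C\delta$. Lemma \ref{lem:iso} now provides $R\in\SO(4)$ with $D(v,R)^2\lesssim\delta$. Since $\xi$ is bounded, a change of variables gives $D(u,R\phi_\xi)^2\lesssim\delta$, and \eqref{eq:goal} is proved. \qed

\section{Proof of Theorem \ref{thm:hedgehog}}\label{sec:hedgehog}

For a tangent vector field $Z$ on $\S^3$, let $H_Z(x):=(x+Z)/|x+Z|$, and let $\mathcal KZ$ be the trace-free symmetric part of the covariant derivative of $Z$. The operator $\mathcal K^*\mathcal K$ is elliptic. Its kernel is the space $\mathfrak k$ of conformal vector fields $x\mapsto Bx+b^\top(x)$, where $B$ is skew-symmetric and $b\in\R^4$.

\step{0. The second variation}
Write the singular values of $\nabla H_Z$ as $J^{1/3}e^{s_i}$, with $\sum s_i=0$. Up to cubic terms,
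\[
e_2=J^{2/3}\Big(1+\tfrac23\sum s_i^2\Big)\,,\quad e_4=J^{4/3}\Big(1+\tfrac23\sum s_i^2\Big)\,,\quad\sum s_i^2=|\mathcal KZ|^2\,,
\]
and $(J-1)^2=(\dv Z)^2$. Since $\fint J=1$, we obtain
\begin{equation}\label{eq:hessian}
\delta_\mu(H_Z)=\frac{2-\mu}9\fint(\dv Z)^2+\frac{2(\mu+1)}3\fint|\mathcal KZ|^2+O(\|Z\|_{C^1}^3)\,.
\end{equation}

\step{1. A family of hedgehogs}
Let $\mathcal G_\mu(H)$ be the $L^2$-gradient of $\Sk_\mu$ at $H$, which is a tangent field along $H$. For $(\mu,\xi)$ near $(2,0)$, we look for $K\in\mathfrak k$ and for a $C^{2,\alpha}$ vector field $W\perp\mathfrak k$ such that
\begin{equation}\label{eq:LS}
\mathcal G_\mu(H)=J_H\,K\circ H\,,\qquad H=H_{\xi^\top+W}\,.
\end{equation}
Near the identity, this equation is equivalent to its projection onto $T_x\S^3$. The projected equation is given by a smooth map of $(\mu,\xi,W,K)$ with values in $C^{0,\alpha}$ vector fields, and it holds at $(\mu,0,0,0)$. By \eqref{eq:hessian}, its linearization at $(2,0,0,0)$ is $(\xi,W,K)\mapsto4\mathcal K^*\mathcal KW-K$. This does not depend on $\xi$, and it is an isomorphism in $(W,K)$.

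The implicit function theorem gives a unique small solution. It is smooth in $(\mu,\xi)$ and satisfies
\begin{equation}\label{eq:W}
\|W\|_{C^{2,\alpha}}+|K|\lesssim|\xi|\,(|\xi|+|\mu-2|)\,.
\end{equation}
We call the corresponding diffeomorphism $H_{\mu,\xi}$. It is smooth by elliptic regularity. Uniqueness implies
\begin{equation}\label{eq:equiv}
H_{\mu,O\xi}=O\circ H_{\mu,\xi}\circ O^{-1}\qquad\text{for all }O\in\mathrm O(4)\,,
\end{equation}
and likewise for $K$. Hence $H_{\mu,\xi}$ is a hedgehog. No nonzero skew-symmetric matrix commutes with the stabilizer of $\xi$, so $K=b^\top$ for some $b\in\R^4$.

\step{2. Minimality among centered maps}
Let $H:=H_{\mu,\xi}$. We claim that, if $(\mu,\xi)$ is close enough to $(2,0)$, then
\begin{equation}\label{eq:centered}
\Sk_\mu(v\circ H)\geq\Sk_\mu(H)\qquad\text{for all }v\in\A\text{ with }\fint v=0\,,
\end{equation}
with equality only if $v$ is a rotation. By Lemma \ref{lem:iso}, after a rotation of the target we may assume that $D(v,\id)^2\lesssim\delta_2(v)$.

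Changing variables, we can write
\[
\Phi(v):=\Sk_\mu(v\circ H)-\Sk_2(v)-\fint\langle b,v\rangle=\fint Q_2(x,\nabla v)+Q_4(x,{\wedge^2}\nabla v)-\langle b,v\rangle\,.
\]
Here $Q_2$ and $Q_4$ are quadratic forms. Both $|b|$ and the $C^1$-norms of their coefficients are $O(\eta)$, where $\eta:=|\xi|+|\mu-2|$.

Let $w:=v-\id$. The difference ${\wedge^2}\nabla v-{\wedge^2}\nabla\id$ is the sum of ${\wedge^2}\nabla w$ and of a term which is linear in $\nabla w$. Expanding the two quadratic forms and integrating the linear terms by parts, we find
\[
\Phi(v)-\Phi(\id)=\fint\langle V,w\rangle+O\big(\eta\,D(v,\id)^2\big)\,,
\]
where $V$ is continuous, independent of $v$, and $|V|\lesssim\eta$.

By \eqref{eq:LS}, the first variation of $\Phi$ at the identity along a tangent field $Z$ is
\[
\fint J_H\,\langle b,Z\circ H\rangle-\fint\langle b,Z\rangle=0\,.
\]
Thus $V(x)$ is parallel to $x$. As in \cite{GLZ}, the constraint $|v|=1$ gives $\langle x,w\rangle=-|w|^2/2$, so the linear term is in fact quadratic. Since $v$ and $\id$ have zero mean,
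\[
\Sk_\mu(v\circ H)-\Sk_\mu(H)=\delta_2(v)+\Phi(v)-\Phi(\id)\geq(c-C\eta)\,D(v,\id)^2\,.
\]
This proves the claim.

\step{3. The reduced energy}
Let $|e|=1$. By \eqref{eq:equiv}, the smooth function $\delta_\mu(H_{\mu,te})$ is even in $t$ and independent of $e$. It therefore equals $\Lambda(\mu,t^2)$ for a smooth function $\Lambda(\mu,s)$ with $\Lambda(\mu,0)=0$. Since $\dv e^\top=-3\langle e,x\rangle$, \eqref{eq:hessian} and \eqref{eq:W} give
\[
\partial_s\Lambda(\mu,0)=\frac{2-\mu}4+O(|\mu-2|^2)\,.
\]
Theorem \ref{thm:main} implies
\begin{equation}\label{eq:quartic}
\delta_2(u)\gtrsim\inf_{R\in\SO(4)}\|u-R\|_2^4\geq\Big|\fint u\Big|^4\qquad\text{for all }u\in\A\,.
\end{equation}
As $\fint H_{2,te}=\frac34te+O(t^2)$, we deduce that $\Lambda(2,s)\gtrsim s^2$, and so $\partial_s^2\Lambda(2,0)>0$.

We fix a small $r>0$ such that Step 2 applies and $\partial_s^2\Lambda(\mu,|\xi|^2)\sim1$ whenever $|\xi|\leq r$ and $|\mu-2|\leq r$. For $\mu>2$ close enough to $2$, the function $\Lambda(\mu,\cdot)$ then has a unique minimum point $s_\mu$ in $[0,r^2]$. Moreover $s_\mu\sim\mu-2$ and $\Lambda(\mu,s_\mu)<0$. We set $H_\mu:=H_{\mu,\sqrt{s_\mu}e}$, so that $\|H_\mu-\id\|_{C^2}\sim(\mu-2)^{1/2}$ by \eqref{eq:W}.

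\step{4. Centering a competitor}
Let $u\in\A$ satisfy $\delta_\mu(u)\leq0$. Then $\delta_2(u)\leq\mu-2$. By \eqref{eq:quartic}, after a rotation of the target we have $\|u-\id\|_2\lesssim(\mu-2)^{1/4}$. Consider the continuous map
\[
M(\xi):=\fint u\circ H_{\mu,\xi}^{-1}=\fint u\,J_{H_{\mu,\xi}}\,,\qquad|\xi|\leq r\,.
\]
With $Z=\xi^\top+W$ we have $J_{H_{\mu,\xi}}=1+\dv Z+O(|\xi|^2)$. Since $W\perp\mathfrak k$, we also have $\fint x\dv Z=-\fint Z=-\frac34\xi$. Therefore
\[
M(\xi)=-\tfrac34\xi+O\big(|\xi|^2+(\mu-2)^{1/4}\big)\,.
\]
If first $r$ and then $\varepsilon_0$ are chosen small, then $\langle M(\xi),\xi\rangle<0$ for $|\xi|=r$. By Brouwer's theorem, $M$ has a zero $\xi$. Applying \eqref{eq:centered} to $v:=u\circ H_{\mu,\xi}^{-1}$, we obtain
\[
\delta_\mu(u)\geq\Lambda(\mu,|\xi|^2)\geq\Lambda(\mu,s_\mu)=\delta_\mu(H_\mu)\,.
\]
Equality forces $v$ to be a rotation and $|\xi|^2=s_\mu$. In view of \eqref{eq:equiv} and of the invariance of $\Sk_\mu$ under isometries, this completes the proof. \qed

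\appendix

\section{Optimality of the range and of the exponents}\label{app:opt}

Let $\xi=te$ with $|e|=1$. Changing variables and using \eqref{eq:rho}, we compute
\[
E_4(\phi_\xi)=\fint\rho_\xi^4=\fint\frac1{\rho_{-\xi}}=\cosh t\,,\qquad
E_2(\phi_\xi)=\fint\rho_\xi^2=\fint\rho_{-\xi}=\frac2{1+\cosh t}\,.
\]
This gives the following formula, cf.\ \cite{MR,Manton}:
\[
\delta_\mu(\phi_\xi)=\frac{(\cosh t-1)(\cosh t+1-\mu)}{\cosh t+1}\,.
\]
If $\mu>2$, it is negative for small $t\neq0$, so the identity is not even a local minimizer.

If $\mu\leq2$ and $|t|\leq1$, then $\delta_\mu(\phi_\xi)\sim(2-\mu)t^2+t^4$, whereas the distance of $\phi_\xi$ from $\SO(4)$ is of order $|t|$. Hence the two terms containing $\xi$ in \eqref{eq:main} have the optimal order.

Finally, let $Z\perp\mathfrak k$ be smooth and nonzero. For small $t$, the distance of $H_{tZ}$ from the M\"obius group is of order $|t|$, while $\delta_\mu(H_{tZ})=O(t^2)$ by \eqref{eq:hessian}. Thus the power of $D$ in \eqref{eq:main} cannot be lowered.

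\end{document}
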